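\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Db}{{\mathbf D^{\mathrm b}}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
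\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}

\title{Optimal Lefschetz collections on spinor and other minuscule varieties, over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a full exceptional Lefschetz collection over $\bZ$ on every minuscule variety, in particular on all spinor varieties and on the Freudenthal variety. Its rows correspond to the orbits of a Coxeter element, and its residual category is completely orthogonal. In every characteristic, the shape of any Lefschetz decomposition refines this one. On complex spinor varieties we realise the optimal shape by a strong collection of explicit vector bundles. This yields a noncommutative crepant resolution of the cone over $OG_+(n,2n)$ when $n-1$ is a power of $2$.
\end{abstract}

\maketitle

\section{Introduction}

The study of exceptional collections on a rational homogeneous variety $X=G/P$ began with projective spaces, Grassmannians and quadrics \cite{Bei,Kap}. Collections of maximal length for the classical groups were constructed in \cite{KP}, and Grassmannians were treated in arbitrary characteristic in \cite{BLV,Efi}. By a theorem of Samokhin and van der Kallen \cite{SvdK}, every $G/P$ has a full exceptional collection over $\bZ$.

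Homological projective duality and categorical resolutions \cite{Kuz07,Kuz08} require more, namely a \emph{Lefschetz decomposition}
\[
\Db(X)=\langle\cA_0,\cA_1(1),\dots,\cA_{h-1}(h-1)\rangle,\qquad \cA_0\supset\cA_1\supset\dots\supset\cA_{h-1},
\]
with $\cA_0$ as small as possible. When $h$ is the Fano index, the orthogonal of $\langle\cA_{h-1},\dots,\cA_{h-1}(h-1)\rangle$ is the \emph{residual category}, which is expected to reflect the quantum cohomology of $X$ \cite{KS}. In characteristic zero, Lefschetz collections were found on Grassmannians \cite{Fon}, on the Cayley plane \cite{FM} and on $OG_+(5,10)$ \cite{Kuz06}. The closest work to ours is by Benedetti, Faenzi and Smirnov \cite{BFS}. On the complex variety $OG_+(6,12)$ they construct a full collection made of three bundles with ten twists each and one bundle with two twists, and they show that its residual category is completely orthogonal. On $E_7/P_7$ they obtain a numerical analogue.

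We extend their theorem to all minuscule varieties and all characteristics, and prove that the result is optimal. Let $G$ be split, simple, simply connected and simply laced, of rank at least $2$, with Weyl group $W$. Let $X=G/P$ correspond to a minuscule weight $\omega$. Thus $X$ is a Grassmannian, an even-dimensional quadric, a spinor variety, $E_6/P_1$ or $E_7/P_7$. Its index is the Coxeter number $h$, and $\rk K_0(X)=|W\omega|$. A Coxeter element $c$ acts on $W\omega$. Here are some examples, with exponents denoting multiplicities.

\begin{center}
\begin{tabular}{c|c|c|c|c|c|c}
$X$&$OG_+(6,12)$&$OG_+(7,14)$&$OG_+(9,18)$&$OG_+(10,20)$&$E_6/P_1$&$E_7/P_7$\\ \hline\hline
$h$&10&12&16&18&12&18\\ \hline
$\rk K_0(X)$&32&64&256&512&27&56\\ \hline
orbit lengths&$10^3,2$&$12^5,4$&$16^{16}$&$18^{28},6,2$&$12^2,3$&$18^3,2$
\end{tabular}
\end{center}

\begin{maintheorem}\label{A}
Let $X$ be a minuscule variety over $\bZ$ or over any field. There is an exceptional collection $(E_o)$, indexed by the orbits $o$ of $c$ on $W\omega$, such that
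\[
\Db(X)=\langle\cA_0,\cA_1(1),\dots,\cA_{h-1}(h-1)\rangle,\qquad \cA_i=\langle E_o: |o|>i\rangle .
\]
The residual category is generated by a completely orthogonal exceptional collection.
\end{maintheorem}

The \emph{shape} of a Lefschetz decomposition with blocks $\cB_i$ is the partition transposed to $(\rk K_0(\cB_i))_i$. So the shape in Theorem \ref{A} is the list of orbit lengths.

\begin{maintheorem}\label{B}
Over an algebraically closed field, the shape of any Lefschetz decomposition of $\Db(X)$ with respect to $\cO(1)$ is obtained from the list of orbit lengths by splitting parts. In particular, the rank of its first block is at least the number of orbits, with equality only for the shape of Theorem \ref{A}.
\end{maintheorem}

The blocks here need not be generated by exceptional objects. The bound is stronger than a count of ranks: on $OG_+(10,20)$ it gives $30$, whereas $\lceil512/18\rceil=29$.

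For $X=OG_+(n,2n)$ put $N=n-1$, so that $h=2N$. Recording the first $N$ signs of a half-spin weight identifies the orbits of $c$ with the orbits of
\[
w_1w_2\dots w_N\longmapsto w_2\dots w_N(1-w_1)
\]
on binary words. In each orbit $o$, take the lexicographically smallest of the words maximising $\sum_{i<j}(w_j-w_i)$. Let $\lambda(o)$ be the partition whose $i$-th part is the number of $0$'s to the right of the $i$-th $1$ of this word. Write $\cU$ for the tautological bundle.

\begin{maintheorem}\label{C}
Let $X=OG_+(n,2n)$ over $\bC$, with $n\ge3$. In Theorem \ref{A} one can take for $E_o$ a homogeneous vector bundle whose irreducible factors are $\Sigma^{\lambda(o)}\cU^\vee$ and some $\Sigma^\kappa\cU^\vee$ with $\kappa\subsetneq\lambda(o)$. These bundles satisfy
\[
\Ext^{>0}(E_o,E_{o'}(t))=0\qquad\text{for all } o,o' \text{ and all } t\ge0 .
\]
If $n-1$ is a power of $2$, the collection is rectangular and the homogeneous coordinate ring of $X$ has a noncommutative crepant resolution.
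\end{maintheorem}

For $n=6$ the words are $00011$, $00101$, $00110$, $01010$, the partitions are $\emptyset,(1),(1,1),(2,1)$, and we recover the bundles $\cO,\cU^\vee,P,Q$ of \cite{BFS}. Outside Theorem \ref{C} our objects are complexes, and we do not prove that they, or the residual generators, are vector bundles.

Several ideas are borrowed. Selecting one object in each cyclic orbit goes back to \cite{Fon}. The use of two families of Demazure-type objects with a common leading term comes from \cite{SvdK}, and our generation argument adapts \cite{Ana,SvdK}. The real parameter that we add is akin to the slope of a stable envelope, cf.\ \cite{KW}, and its variation imitates the picture of critical values in \cite{KS}. The bundles of Theorem \ref{C} are modelled on those of \cite{KP}. The functors producing them have analogues for Grassmannians in \cite{Hsu,JLZ}. For cones over Grassmannians, see \cite{Kuz08,Doy}.

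Section \ref{s:criterion} contains a general criterion for Lefschetz collections. In Section \ref{s:demazure} we construct semiorthogonal decompositions depending on a real parameter, and in Section \ref{s:minuscule} we vary it to prove Theorem \ref{A}. Theorem \ref{B} is proved in Section \ref{s:optimal}. Theorem \ref{C} is proved in Section \ref{s:spinor}, which uses only Section \ref{s:criterion}. All functors are derived, $\langle-\rangle$ denotes the thick subcategory generated, and $E\equiv F$ mod $\cC$ means that $E$ and $F$ are isomorphic in the Verdier quotient by $\cC$.

\section{A criterion for Lefschetz collections}\label{s:criterion}

In this section we show how to extract a Lefschetz collection from a full exceptional collection whose twists satisfy a certain inequality.

Let $X$ be a smooth projective variety over a field $\Bbbk$, with $\omega_X\simeq\cO(-h)$. Let $c$ be a permutation of a finite set $\Sigma$, with $c^h=\mathrm{id}$. A \emph{cyclic family} consists of objects $E(\sigma,u)\in\Db(X)$ and real numbers $s(\sigma,u)$, for $\sigma\in\Sigma$ and $u\in\bZ$, such that:
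\begin{enumerate}
\item[(C1)] $E(c\sigma,u+1)\simeq E(\sigma,u)(1)$ and $s(c\sigma,u+1)=s(\sigma,u)$;
\item[(C2)] the $E(\sigma,0)$, in some fixed order, form a full exceptional collection;
\item[(C3)] if $\sigma\ne\tau$, $0<u-v\le h/2$ and $\Ext^\bullet(E(\sigma,u),E(\tau,v))\ne0$, then
\[
s(\sigma,u)-s(\sigma,v)<s(\tau,u)-s(\tau,v).
\]
\end{enumerate}
Since (C3) amounts to finitely many strict inequalities, we may perturb $s$ so that $s(-,0)$ is injective. For an orbit $o$, let $\sigma_o\in o$ maximise $s(-,0)$. Put $E_o=E(\sigma_o,0)$ and $\cA_i=\langle E_o:|o|>i\rangle$. A \emph{position} of $\sigma\in o$ is an integer $u\in[0,h-1]$ with $c^u\sigma_o=\sigma$. For such $u$ we have $E(\sigma,u)\simeq E_o(u)$.

\begin{proposition}\label{criterion}
Choose a position $u(\sigma)$ for each $\sigma$. Then the objects $E(\sigma,u(\sigma))$, ordered first by $u(\sigma)$ and then by the twisted order of \textup{(C2)}, form a full exceptional collection. In particular,
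\begin{equation}\label{two}
\Db(X)=\langle\cA_0,\cA_1(1),\dots,\cA_{h-1}(h-1)\rangle=\langle\cA_{h-1},\dots,\cA_1(h-2),\cA_0(h-1)\rangle .
\end{equation}
The residual category is generated by a completely orthogonal exceptional collection.
\end{proposition}

\begin{proof}
Up to shift, $\Ext^\bullet(E(\sigma,u),E(\tau,v))$ is Serre dual to $\Ext^\bullet(E(\tau,v+h),E(\sigma,u))$. As $s$ is $h$-periodic in its second argument, (C3) therefore holds for all $0<u-v<h$.

For $p\in\bR^h$, call a function $u\colon\Sigma\to\{0,\dots,h-1\}$ \emph{$p$-optimal} if $u(\sigma)$ maximises $j\mapsto s(\sigma,j)+p_j$ for each $\sigma$. If $u=u(\sigma)>v=u(\tau)$, then
\[
s(\sigma,u)-s(\sigma,v)\ge p_v-p_u\ge s(\tau,u)-s(\tau,v).
\]
So every $p$-optimal function gives an exceptional collection.

Suppose that two exceptional collections differ in one object and that the first is full. The quotient of $\Db(X)$ by the common objects is equivalent to $\Db(\Bbbk)$. The new object is nonzero there, since the classes of an exceptional collection are independent in $K_0$. Hence the second collection is full too. Changing one value at a time, we see that for fixed $p$ either all $p$-optimal collections are full or none is. Each alternative defines a finite union of closed polyhedra in $\bR^h$. The first holds for $p_0\gg0$ by (C2), so by connectedness it holds everywhere. The case $p=0$ is our first claim. The smallest and the largest positions give \eqref{two}.

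The residual category is equivalent to the quotient of $\Db(X)$ by the $E_o(u)$ with $|o|=h$ and $0\le u<h$. Call $\sigma$ \emph{short} if its orbit has length $\ell<h$, hence $\ell\le h/2$. For any choice of positions, the short elements give a full exceptional collection in the quotient. We claim that the image of $E(\sigma,u)$ does not depend on the position $u$, up to shift.

Let $u$ and $u+\ell$ be positions of $\sigma$, and let $\Gamma$ be the set of elements with the same positions as $\sigma$. Every short $\tau\notin\Gamma$ has a position outside $[u,u+\ell]$. Indeed, the complement consists of $h-\ell-1$ consecutive residues modulo $h$. This suffices unless both orbits have length $h/2$, in which case a failure would mean $\tau\in\Gamma$. Fix such positions. However we place the elements of $\Gamma$ at $u$ or $u+\ell$, their images generate the same subcategory. Let $Y_1,\dots,Y_m$ be the images at $u$, in order, and $Z_1,\dots,Z_m$ the corresponding images at $u+\ell$. For each $j$, the sequence $(Y_1,\dots,Y_j,Z_{j+1},\dots,Z_m)$ is a full exceptional collection of this subcategory. So $Y_j$ is a shift of $Z_j$, which proves the claim.

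Finally, given short $\sigma\ne\tau$, we can place $\sigma$ in $[h/2,h)$ and $\tau$ in $[0,h/2)$, or conversely. Hence their images are orthogonal in both directions.
\end{proof}

\section{Twisting Demazure functors}\label{s:demazure}

From now on $X$ is minuscule, over a field $\Bbbk$. Our goal here is to attach semiorthogonal decompositions of $\Db(X)$ to a real number $t$, and to compare them for nearby values of $t$.

\subsection{Weights}
Let $\Lambda$ be the weight lattice, with the inner product for which roots have square length $2$. We write $\alpha_i,\omega_i,s_i$ ($i\in I$) and $\rho$ as usual. Let $\omega=\omega_{i_0}$ and $J=I\setminus\{i_0\}$, and let $L$ be the Levi factor of $P$. For $T\subset I$, let $w_T$ be the longest element of $W_T$, and let $\pi_T\colon G/B\to G/P_T$ be the projection. Put $\pi=\pi_J$ and $w_0=w_I$. We have $w_J\rho=h\omega-\rho$.

For $\lambda\in\Lambda$, let $\cL_\lambda$ be the line bundle on $G/B$, globally generated when $\lambda$ is dominant. If $\lambda$ is $L$-dominant, $\cU_\lambda$ is the bundle on $X$ given by the simple $L$-module of highest weight $\lambda$.

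For $\mu\in W\omega$, let $w_\mu$ be the shortest element with $w_\mu\mu=\omega$. These are the elements of $W$ sending the dominant chamber into the $L$-dominant cone. If $(\mu,\alpha_i)=1$, then $w_{\mu-\alpha_i}=w_\mu s_i>w_\mu$. If $(\mu,\alpha_i)=0$, then $w_\mu s_i=s_jw_\mu$ for some $j\in J$. We order $W\omega$ by dominance.

Let $\epsilon_i\in\{0,1\}$ be the parity of the distance from $i$ to $i_0$ in the Dynkin diagram. Let $(\eta_i)$ be a positive eigenvector of its adjacency matrix; the eigenvalue is $2\cos(\pi/h)$. Put $\beta_\epsilon=\sum_{\epsilon_i=\epsilon}\eta_i\alpha_i$. Then $\beta_0+\beta_1$ is strictly dominant and fixed by $-w_0$, so
\[
\|x\|=\max_{w\in W}(wx,\beta_0+\beta_1)
\]
is a $W$-invariant norm on $\Lambda_\bR$. We have $\|y\|<\|x\|$ for $y\in\conv(Wx)\setminus Wx$. In particular,
\begin{equation}\label{convex}
\|y\|<\|x\|\quad\text{if $y$ is $L$-dominant and }0\ne x-y\in\textstyle\sum_{j\in J}\bR_{\ge0}\alpha_j .
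\end{equation}

\subsection{Nil-Coxeter relations}
For a class $\xi\in\Lambda_\bR/\Lambda$, let $\cT_\xi$ be a copy of $\Db(G/B)$. We write its objects formally as $\cL_y\otimes F$ with $y\in\xi+\Lambda$, subject to $\cL_{y+\lambda}=\cL_y\otimes\cL_\lambda$ for $\lambda\in\Lambda$. We also write $\cL_y$ for the functor $\cL_y\otimes-$.

Let $D_i=\pi_{\{i\}}^*\pi_{\{i\}*}$ be the Demazure functors. Their product along any reduced word of $w_T$ is $\pi_T^*\pi_{T*}$, by the rationality of Bott--Samelson resolutions \cite[II.14]{Jan}. If $(\xi,\alpha_i)\notin\bZ$, define
\[
K_i=\cL_{s_iy}\,D_i\,\cL_{-y}\colon\cT_\xi\to\cT_{s_i\xi},\qquad\text{where } y\in\xi+\Lambda,\quad 0<(y,\alpha_i)<1 .
\]
By the projection formula this is independent of $y$. Explicitly,
\begin{equation}\label{round}
K_i(\cL_\xi\otimes F)=\cL_{s_i\xi}\otimes D_i^m(F),\qquad D_i^m=\cL_{-ms_i\omega_i}D_i\cL_{m\omega_i},\quad m=\lfloor(\xi,\alpha_i)\rfloor .
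\end{equation}
The cohomology of line bundles on $\bP^1$ gives the following.
\begin{enumerate}
\item[$(*)$] $K_i\cL_x$ is an equivariant iterated extension of shifts of objects $\cL_y$, with $y$ in the open segment between $x$ and $s_ix$, together with one copy of $\cL_{s_ix}$ if $(x,\alpha_i)>0$.
\end{enumerate}
Call $\xi$ \emph{generic} if $(\xi,\alpha)\notin\bZ$ for all roots $\alpha$.

\begin{lemma}\label{nil}
For generic classes the following hold.
\begin{enumerate}
\item The $K_i$ satisfy the braid relations and $K_iK_i=0$. So they define functors $K_w$, and $K_vK_w$ equals $K_{vw}$ if $\ell(vw)=\ell(v)+\ell(w)$ and is zero otherwise.
\item $H^\bullet(K_iF\otimes F')\simeq H^\bullet(F\otimes K_iF')$ for $F\in\cT_{-s_i\xi}$ and $F'\in\cT_\xi$.
\item If $0<(y,\alpha_j)<1$ for all $j\in T$, then $K_{w_T}=\cL_{w_Ty}\,\pi_T^*\pi_{T*}\,\cL_{-y}$ on $\cT_y$.
\end{enumerate}
\end{lemma}

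\begin{proof}
(1) Compute the two factors of $K_iK_i$ with $y$ and $s_iy+\omega_i$. The product then contains $D_i\cL_{-\omega_i}D_i=0$.

For $i\neq j$, choose $y$ such that $a=(y,\alpha_i)$ and $b=(y,\alpha_j)$ lie in $(0,1)$. If $i,j$ are not adjacent, or if $a+b<1$, each factor of the braid relation can be computed with the corresponding reflection of $y$. The relation then reduces to the one for $D_i,D_j$. If $a+b>1$, consider the anti-equivalence $\Theta(\cL_x\otimes F)=\cL_{-x-\rho}\otimes F^\vee$. Relative duality reads $(D_iF)^\vee=D_i(F^\vee\otimes\cL_{-\alpha_i})[1]$, and it gives $\Theta(K_iF)\simeq K_i(\Theta F)[1]$. Since $\Theta$ replaces $(a,b)$ by $(1-a,1-b)$, we are back in the previous case.

(2) Compute $K_iF'$ with $y$ and $K_iF$ with $-s_iy$, and use the projection formula.

(3) Every $j\in T$ ends a reduced word of $w_T$, and $D_jD_j=D_j$. Hence $K_{w_T}\cL_y=K_{w_T}\cL_y\pi_T^*\pi_{T*}$. By the projection formula, it remains to show that $M=\cL_{-w_Ty}\otimes K_{w_T}(\cL_y)$ is $\cO$. By $(*)$, the cohomology sheaves of $M$ contain the weight $0$ exactly once, in degree $0$. Their other weights lie in $\conv(W_Ty)-w_Ty$, so they are nonzero nonnegative combinations of the $\alpha_j$ with $j\in T$. Every $j\in T$ also begins a reduced word of $w_T$, so $M$ is in the image of $D_j$. Its set of weights is therefore $W_T$-invariant, and applying $w_T$ shows that there are no other weights.
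\end{proof}

\subsection{Two families of generators}
Put $\xi_t=\rho/2-t\omega$ for $t\in\bR$, so that $-w_J\xi_t=\xi_{h/2-t}$. Define
\[
\cC_t^{<a}=\big\langle\cU_\lambda:\ \|\lambda+\xi_t\|<\tfrac12\|\rho\|+a\big\rangle ,
\]
and similarly $\cC_t^{\le a}$. Now let $t\notin\frac12\bZ$. Then $(\xi_t,\alpha)\notin\bZ$ for every root $\alpha$ outside $L$, so we can form
\[
\Phi^t_\mu=\pi_*\cL_{-\xi_t}K_{w_\mu}\colon\cT_{w_\mu^{-1}\xi_t}\to\Db(X).
\]
By \eqref{round}, the underlying functor on $\Db(G/B)$ does not change when $\xi_t$ is replaced by a nearby generic $\xi$. This allows us to use Lemma \ref{nil}. For instance, $\cL_{w_J\xi}\pi^*\Phi_\mu^t=K_{w_Jw_\mu}$, whence
\begin{equation}\label{kill}
\Phi^t_\mu K_i=0\qquad\text{if }(\mu,\alpha_i)\le0 .
\end{equation}

If $\lambda$ is $L$-dominant, then $\lambda+\xi_t$ is regular. So $\lambda+\xi_t=w_\mu y$ for a unique $\mu=\mu_t(\lambda)$ and a unique dominant $y$. We set
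\[
\nabla_t(\lambda)=\Phi_\mu^t(\cL_y),\qquad\Delta_t(\lambda)=\nabla_{h/2-t}(-w_J\lambda)^\vee .
\]
Call $\lambda$ \emph{reduced} if $0<(y,\alpha_i)<1$ for all $i$.

\begin{lemma}\label{families}
Let $t\notin\frac12\bZ$.
\begin{enumerate}
\item $\Delta_t(\lambda)\equiv\cU_\lambda\equiv\nabla_t(\lambda)$ modulo the $\cU_\kappa$ with $\|\kappa+\xi_t\|<\|\lambda+\xi_t\|$.
\item $\Ext^\bullet(\Delta_t(\lambda),\Phi^t_\nu F)=0$ for all $F$, unless $\mu_t(\lambda)\le\nu$.
\item If $\lambda$ is reduced, then $\Ext^\bullet(\Delta_t(\lambda),\nabla_t(\lambda))=\Bbbk$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By $(*)$, $\nabla_t(\lambda)$ is an extension of $\pi_*\cL_\lambda$ and of shifts of $\pi_*\cL_\kappa$ with $\|\kappa+\xi_t\|<\|\lambda+\xi_t\|$. Let $\cU_\theta$ be a factor of a cohomology sheaf of $\pi_*\cL_\kappa$. Looking at its lowest weight, $(*)$ and Lemma \ref{nil}(3) give $\theta+\xi\in\conv W_J(\kappa+\xi)$ for generic $\xi$ near $\xi_t$. In the limit, $\|\theta+\xi_t\|\le\|\kappa+\xi_t\|$. By Kempf vanishing and \eqref{convex}, $\pi_*\cL_\lambda$ is a bundle with one factor $\cU_\lambda$, all other factors having smaller norm. This proves the claim for $\nabla_t$. Dualising gives it for $\Delta_t$.

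(2), (3) Write $\lambda+\xi=w_\mu y$ for generic $\xi$ near $\xi_t$, and put $v=w_Jw_\mu w_0=w_{w_0\mu}$. Then $\Delta_t(\lambda)^\vee=\pi_*(\cL_{w_J\xi}\otimes K_v\cL_{-w_0y})$. The projection formula and Lemma \ref{nil} give
\[
\Ext^\bullet(\Delta_t(\lambda),\Phi^t_\nu F)=H^\bullet(K_v\cL_{-w_0y}\otimes K_{w_J}K_{w_\nu}F)=H^\bullet(\cL_{-w_0y}\otimes K_{w_0w_\mu^{-1}}K_{w_\nu}F).
\]
This vanishes unless $\ell(w_\mu^{-1}w_\nu)=\ell(w_\mu)-\ell(w_\nu)$, which implies $\mu\le\nu$. If $\lambda$ is reduced, then $K_{w_0}\cL_y=\cL_{w_0y}$ by Lemma \ref{nil}(3), and (3) follows.
\end{proof}

For a lower set $S\subset W\omega$, put $\cN_t(S)=\langle\nabla_t(\lambda):\mu_t(\lambda)\in S\rangle$ and $\cD_t(S)=\langle\Delta_t(\lambda):\mu_t(\lambda)\notin S\rangle$. These categories are semiorthogonal by (2). By (1) and induction on the norm, together they generate all the $\cU_\lambda$. Therefore
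\begin{equation}\label{sod}
\Db(X)=\langle\cN_t(S),\cD_t(S)\rangle .
\end{equation}
By (2), $\cN_t(S)$ contains the whole image of $\Phi_\nu^t$ for each $\nu\in S$.

\subsection{Reduced weights}
For all $\mu$ and $i$ we have $(w_\mu^{-1}\rho,\alpha_i)\equiv1+\epsilon_i(\mu,\alpha_i)\bmod2$. Indeed, this holds for $\mu=\omega$. When $\mu$ is replaced by $\mu-\alpha_j$, both sides change by $\epsilon_i\equiv1+\epsilon_j$ if $i$ is adjacent to $j$, and by an even number otherwise. So for any real $t$, if $\lambda+\xi_t=w_\mu y$, then
\begin{equation}\label{parity}
(y,\alpha_i)\equiv\tfrac12+(\mu,\alpha_i)\big(\tfrac{\epsilon_i}2-t\big)\mod\bZ .
\end{equation}
For $t\notin\frac12\bZ$ these numbers are not integers. Hence each $\mu$ has exactly one reduced weight, given by
\begin{equation}\label{reduced}
(y,\alpha_i)=\tfrac12+(\mu,\alpha_i)\,\big\{\tfrac{\epsilon_i}2-t\big\},
\end{equation}
where $\{x\}\in(-\frac12,\frac12)$ denotes $x$ minus the nearest integer.

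\begin{lemma}\label{tensor}
Let $t\in\bR$, let $\lambda$ be $L$-dominant, and write $\lambda+\xi_t=w_\mu y$ with $y$ dominant. Suppose $(y,\alpha_i)\ge1$, and let $W'$ be the stabiliser of $y-\omega_i$. Let $V_i$ be the simple $G$-module of highest weight $\omega_i$. Then $\lambda'=\lambda-w_\mu\omega_i$ is $L$-dominant and $\|\lambda'+\xi_t\|<\|y\|$. The factors of $\cU_{\lambda'}\otimes V_i$ are the $\cU_\kappa$ with $\kappa+\xi_t\in w_\mu W'y$, once each, and some $\cU_\kappa$ with $\|\kappa+\xi_t\|<\|y\|$.

Consequently, for $t\notin\frac12\bZ$, the categories $\cC_t^{<a}$ and $\cC_t^{\le a}$ are generated by the $\cU_\lambda$ with $\lambda$ reduced and satisfying the defining inequality.
\end{lemma}

\begin{proof}
The point $x'=w_\mu(y-\omega_i)$ is $L$-dominant, and $(x',\alpha_j)\in\frac12+\bZ$ for $j\in J$. So $\lambda'$ is $L$-dominant, as is every chamber containing $x'$. For a weight $\nu$ of $V_i$ we have $\|x'+\nu\|\le\|x'\|+\|\omega_i\|=\|y\|$, with equality exactly when $\nu\in w_\mu W'\omega_i$. By \eqref{convex}, an $L$-dominant weight $\kappa$ of the tensor product has $\|\kappa+\xi_t\|<\|y\|$ unless it is one of those listed. For the same reason, the listed weights have multiplicity one and lie below no other $L$-dominant weight. So each is the highest weight of exactly one factor.

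If $t\notin\frac12\bZ$ and $\lambda$ is not reduced, then some $(y,\alpha_i)>1$, and $W'$ is trivial. Thus $\cU_\lambda$ is generated by bundles of smaller norm, and we conclude by induction.
\end{proof}

\subsection{Crossing a wall}
Let $t_0\in\frac12\bZ$, and let $t_-<t_0<t_+$ be close to it. Call $i$ \emph{active} if $\epsilon_i\equiv2t_0+1\bmod2$. The active reflections commute. At $t=t_0$, the number \eqref{parity} is an integer exactly when $i$ is active and $(\mu,\alpha_i)\ne0$.

\begin{lemma}\label{wall}
If the lower set $S$ is stable under the active reflections, then $\cN_{t_-}(S)=\cN_{t_+}(S)$.
\end{lemma}

\begin{proof}
Using \eqref{round}, regard $\Phi_\nu^{t_\pm}$ as functors $\Phi_\nu^\pm$ on $\cT_{w_\nu^{-1}\xi_{t_0}}$. Let $(\nu,\alpha_i)=1$. If $i$ is inactive, then $\Phi^\pm_{\nu-\alpha_i}=\Phi^\pm_\nu K_i$. If $i$ is active, then $\nu$ and $\nu-\alpha_i$ have the same source category, and $\Phi^\pm_{\nu-\alpha_i}=\Phi^\pm_\nu K_i^\pm$. Here $K_i^+$ and $K_i^-$ are given by \eqref{round} with exponents $m=(\xi,\alpha_i)\in\bZ$ and $m-1$, and they depend only on the class of $\xi$. The kernel of $D_i^m$ is the $m$-th power of the line bundle of the diagonal in $G/B\times_{G/P_{\{i\}}}G/B$. Restriction to the diagonal gives a triangle
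\[
K_i^-F\to K_i^+F\to F .
\]

We claim that $\Phi_\nu^+F$ is generated by the objects $\Phi^-_{\nu'}F$ with $\nu'=\nu+\sum_{j\in T}\alpha_j$, where $T$ runs over the sets of active nodes $j$ with $(\nu,\alpha_j)=-1$. This is clear for $\nu=\omega$. Assume it for $\nu$, let $(\nu,\alpha_i)=1$, and let us prove it for $\nu-\alpha_i$.

If $i$ is active, then $(\nu',\alpha_i)=1$. By the triangle, $\Phi_{\nu'}^-K_i^+F$ is an extension of $\Phi^-_{\nu'-\alpha_i}F$ and $\Phi^-_{\nu'}F$, which correspond to $T$ and $T\cup\{i\}$. If $i$ is inactive and $T$ contains a neighbour of $i$, then $(\nu',\alpha_i)\le0$, so $\Phi^-_{\nu'}K_i=0$ by \eqref{kill}. In the remaining case $\Phi^-_{\nu'}K_i=\Phi^-_{\nu'-\alpha_i}$, which corresponds to $T$. This proves the claim.

Each $\nu'$ is obtained from $\nu$ by active reflections, so $\cN_{t_+}(S)\subset\cN_{t_-}(S)$. The opposite inclusion is symmetric.
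\end{proof}

\section{A Lefschetz collection on minuscule varieties}\label{s:minuscule}

We now arrange the decompositions \eqref{sod} into a cyclic family. The bookkeeping takes place in the Coxeter plane.

\subsection{The Coxeter plane}
The product $(\beta_\epsilon,\alpha_i)$ equals $2\eta_i$ if $\epsilon_i=\epsilon$, and $-2\cos(\pi/h)\eta_i$ otherwise. So $\beta_0$ and $\beta_1$ have the same length and form an angle $\pi-\pi/h$. Write $\bar x$ for the orthogonal projection of $x$ to the plane they span. Then $\bar\alpha_i$ is a positive multiple of $\beta_{\epsilon_i}$, and $c_\epsilon=\prod_{\epsilon_i=\epsilon}s_i$ acts on the plane as the reflection negating $\beta_\epsilon$. We take $c=c_0c_1$ and $\Sigma=W\omega$.

By \eqref{reduced}, the reduced weight $\lambda$ attached to $\mu$ satisfies
\[
\|\lambda+\xi_t\|=\tfrac12\|\rho\|+(\mu,\gamma(t)),\qquad\gamma(t)=\{-t\}\beta_0+\{\tfrac12-t\}\beta_1 .
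\]
Between two consecutive points of $\frac12\bZ$, the vector $\gamma(t)$ moves linearly from $\beta_{1-\epsilon}/2$ to $-\beta_\epsilon/2$, where $\epsilon$ is the parity that is active at the right endpoint.

Let $g_t\in W$ be constant on these intervals, equal to $1$ on $(0,\frac12)$, and such that $g_{t_+}=g_{t_-}c_\epsilon$ at each wall with active parity $\epsilon$. Then $g_{t+1}=cg_t$, and $z(t)=g_t\gamma(t)$ extends continuously to $\bR$. Each segment of this path subtends the angle $\pi/h$. It is the mirror image of the previous segment in the line joining the origin to their common vertex. So $z(t)$ runs around a regular $2h$-gon, and
\[
z(t+1)=cz(t),\qquad z(t+h/2)=-z(t).
\]
Let $z^\perp(t)$ be $z(t)$ turned by a right angle against the direction of motion. Then
\begin{equation}\label{sign}
(z(s),z^\perp(t))>0\ \text{ for } t-\tfrac h2<s<t,\qquad (z(s),z^\perp(t))<0\ \text{ for } t<s<t+\tfrac h2 .
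\end{equation}
Taking for $s$ the two walls next to $t\notin\frac12\bZ$, we see that $g_t^{-1}z^\perp(t)$ is strictly dominant.

For $\sigma\in\Sigma$ put $a_t(\sigma)=(\sigma,z(t))$ and $b_t(\sigma)=(\sigma,z^\perp(t))$. Let $\lambda_t(\sigma)$ be the reduced weight attached to $\mu=g_t^{-1}\sigma$, so that $\|\lambda_t(\sigma)+\xi_t\|=\frac12\|\rho\|+a_t(\sigma)$. Call $t$ \emph{general} if $t\notin\frac12\bZ$ and $b_t(\sigma)=b_t(\tau)$ implies $\bar\sigma=\bar\tau$. A bounded interval contains finitely many values that are not general.

\subsection{The exceptional objects}
Let $t$ be general. The sets $S_b=\{g_t^{-1}\sigma:b_t(\sigma)<b\}$ are nested lower sets. So \eqref{sod} gives a semiorthogonal decomposition with one component for each value $b$ of $b_t$. Let $\pr_b$ be the projection functors, and put
\[
E_t(\sigma)=\pr_{b_t(\sigma)}\cU_{\lambda_t(\sigma)} .
\]
This object is locally constant in $t$, and $E_{t+1}(c\sigma)=E_t(\sigma)(1)$.

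\begin{proposition}\label{objects}
The $E_t(\sigma)$ form a full exceptional collection. For $\sigma\neq\tau$ we have $\Ext^\bullet(E_t(\sigma),E_t(\tau))=0$ unless $b_t(\sigma)<b_t(\tau)$. Moreover,
\[
E_t(\sigma)\equiv\cU_{\lambda_t(\sigma)}\bmod\cC_t^{<a_t(\sigma)},\qquad\cC_t^{<a}=\langle E_t(\tau):a_t(\tau)<a\rangle .
\]
\end{proposition}

\begin{proof}
Write $\Delta_\sigma$ and $\nabla_\sigma$ for the objects attached to $\lambda_t(\sigma)$. Fix $b$. Put $G_\tau=\nabla_\tau$ if $b_t(\tau)<b$, and $G_\tau=\Delta_\tau$ otherwise. By Lemmas \ref{families}(1) and \ref{tensor}, the $G_\tau$ with $a_t(\tau)<a$ generate $\cC_t^{<a}$, for every $a\le\infty$. Each $G_\tau$ lies in $\cN_t(S_b)$ or in $\cD_t(S_b)$. As $b$ is arbitrary, $\cC_t^{<a}$ is stable under all the projection functors.

Since $t$ is general, all $\sigma$ with $b_t(\sigma)=b$ have the same value $a=a_t(\sigma)$. The functor $\pr_b$ kills $G_\tau$ whenever $b_t(\tau)\ne b$, so it kills $\cC_t^{<a}$. Hence $E_t(\sigma)\simeq\pr_b\Delta_\sigma\simeq\pr_b\nabla_\sigma$, and these objects generate the component of index $b$.

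The object $\Delta_\sigma$ has no components of index less than $b$, and $\nabla_\sigma$ has none of index greater than $b$. So for $b_t(\sigma)=b_t(\tau)=b$ we get
\[
\Ext^\bullet(E_t(\sigma),E_t(\tau))=\Ext^\bullet(\Delta_\sigma,\nabla_\tau).
\]
By Lemma \ref{families} and the strict dominance of $g_t^{-1}z^\perp(t)$, this is $\Bbbk$ if $\sigma=\tau$ and zero otherwise. Finally, for $b'\ne b$ the functor $\pr_{b'}$ kills $\Delta_\sigma$ or $\nabla_\sigma$, so it sends $\cU_{\lambda_t(\sigma)}$ into $\cC_t^{<a}$. This gives the congruence, and the last equality follows from Lemma \ref{tensor}.
\end{proof}

\begin{lemma}\label{crossing}
Suppose $t_0$ is not general, and let $t_-<t_0<t_+$ be close to it. For each $\sigma$, the two categories
\[
\cR_\pm=\big\langle E_{t_\pm}(\tau):\ \bar\tau\in\bar\sigma-\bR_{>0}\,z(t_0)\big\rangle
\]
coincide, and $E_{t_-}(\sigma)$ is isomorphic to a shift of $E_{t_+}(\sigma)$ modulo this category.
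\end{lemma}

\begin{proof}
Group the objects $E_{t_\pm}(\tau)$ according to the value of $b_{t_0}(\tau)$. The two resulting semiorthogonal decompositions coincide. This is clear from \eqref{sod} if $t_0\notin\frac12\bZ$. Otherwise it follows from Lemma \ref{wall}, because $g_{t_\pm}^{-1}z^\perp(t_0)$ is one and the same dominant vector, orthogonal to the active roots. Let $\pr$ be the projection onto the group containing $\sigma$, and put $a=a_{t_0}(\sigma)$.

By continuity of the norms and Proposition \ref{objects},
\[
\cR_\pm\subset\cC_{t_0}^{<a}\subset\cC_{t_\pm}^{<a_{t_\pm}(\sigma)},
\]
and $\pr$ sends the last category into $\cR_\pm$. So $\cR_+=\langle\pr\cC_{t_0}^{<a}\rangle=\cR_-$, and $E_{t_\pm}(\sigma)\equiv\pr\cU_{\lambda_\pm}$ modulo this category, where $\lambda_\pm=\lambda_{t_\pm}(\sigma)$. It remains to show that $\cU_{\lambda_-}$ is a shift of $\cU_{\lambda_+}$ modulo $\cC_{t_0}^{<a}$.

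If $t_0\notin\frac12\bZ$, then $\lambda_-=\lambda_+$. Otherwise let $\epsilon$ be the active parity and $\mu=g_{t_-}^{-1}\sigma$. By \eqref{reduced}, we have $\lambda_-+\xi_{t_0}=w_\mu y$ and $\lambda_++\xi_{t_0}=w_{c_\epsilon\mu}y$ for the same $y$. Its coordinates $(y,\alpha_i)$ are $\frac12$ at inactive nodes and $\frac12(1-(\mu,\alpha_i))$ at active ones. Let $T$ be the set of nodes with coordinate $1$. Then $w_{c_\epsilon\mu}y=w_\mu(\prod_{i\in T}s_i)y$, and every partial product $w_\mu\prod s_i$ is of the form $w_\nu$.

For $i\in T$, the stabiliser $W'$ of $y-\omega_i$ is generated by $s_i$ and by active reflections fixing $y$. So $W'y=\{y,s_iy\}$. By Lemma \ref{tensor}, the bundles corresponding to $w_\nu y$ and $w_\nu s_iy$ have an extension that vanishes modulo $\cC_{t_0}^{<a}$. They are therefore shifts of one another in the quotient. We conclude by applying this to each $i\in T$ in turn.
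\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $v<p<u$ be general, with $u-v\le h/2$. Apply Lemma \ref{crossing} at all the non-general values between them. By \eqref{sign}, we get
\begin{align*}
E_v(\tau)&\in\big\langle E_p(\tau),\ E_p(\tau'):b_p(\tau')<b_p(\tau)\big\rangle,\\
E_u(\sigma)&\in\big\langle E_p(\sigma),\ E_p(\sigma'):b_p(\sigma')>b_p(\sigma)\big\rangle .
\end{align*}
So if $\sigma\ne\tau$ and $\Ext^\bullet(E_u(\sigma),E_v(\tau))\ne0$, Proposition \ref{objects} forces $b_p(\sigma)<b_p(\tau)$ for all general $p\in(v,u)$.

Fix a general $t$. For $u\in\bZ$ put
\[
E(\sigma,u)=E_{t+u}(\sigma),\qquad s(\sigma,u)=\frac12\int_{t+u-h/2}^{t+u}b_p(\sigma)\,dp .
\]
Since $b_{p-h/2}=-b_p$, we have $s(\sigma,u)-s(\sigma,v)=\int_{t+v}^{t+u}b_p(\sigma)\,dp$. This proves (C3), while (C1) and (C2) were established above. Proposition \ref{criterion} now gives the theorem over any field.

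By \eqref{round}, the objects $\Delta_\sigma$ and $\nabla_\sigma$ are defined over $\bZ$, compatibly with base change. The vanishing of $\Ext^\bullet$ between perfect complexes, and exceptionality, can be tested on the fibres over $\operatorname{Spec}\bZ$. So can generation, since a quasi-coherent complex whose fibres all vanish is zero. Hence the decompositions $\langle\langle\nabla_\tau:b_t(\tau)<b\rangle,\langle\Delta_\tau:b_t(\tau)\ge b\rangle\rangle$ exist over $\bZ$, and their projection functors commute with base change. Define $E_t(\sigma)$ over $\bZ$ as the projection of $\nabla_\sigma$. The function $s$ does not depend on the field, and mutations commute with base change. So all the assertions over $\bZ$ follow from those over fields.\qed

\section{Proof of optimality}\label{s:optimal}

To prove Theorem \ref{B}, we evaluate equivariant Euler characteristics at Kostant's principal element of $G$ \cite{Kos}. This turns semiorthogonality into orthogonality.

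Let $\Bbbk$ be algebraically closed, and let $\mathbb G_m$ act on $X$ through the cocharacter $2\rho$. Every semiorthogonal decomposition of $\Db(X)$ is $\mathbb G_m$-invariant, cf.\ \cite{KO}. Indeed, if $G_i$ are generators of the components, the stabiliser is defined by
\[
\Ext^\bullet(g^*G_j,G_i)=\Ext^\bullet(G_j,g^*G_i)=0\qquad\text{for } i<j,
\]
so it is an open subgroup. By \cite[Theorem 6.2]{Ela}, the equivariant objects lying in the components then form a semiorthogonal decomposition of the equivariant derived category.

In particular the $E_o$, being projections of homogeneous bundles, admit equivariant structures. Thus $K_0^{\mathbb G_m}(X)$ is free over $\bZ[q^{\pm1}]$, with basis $E_o(i)$ for $0\le i<|o|$, and it specialises to $K_0(X)$ at $q=1$. Let $\mathsf K$ be its specialisation at $q=\zeta=e^{\pi\sqrt{-1}/h}$. This is a free $\bZ[\zeta]$-module with a sesquilinear Euler form $\chi$.

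\begin{lemma}
The form $\chi$ on $\mathsf K$ is Hermitian, the above basis is orthonormal, and $\cO(h)$ acts on $\mathsf K$ by $(-1)^{\dim X}$.
\end{lemma}

\begin{proof}
The tangent weights at the fixed points are the numbers $(2\rho,\alpha)$ for certain roots $\alpha$. They are nonzero and less than $2h$ in absolute value, so the localisation formula can be evaluated at $\zeta$. The weights of $\cO(1)$ at the fixed points are $\pm(2\rho,\mu)$, and they are congruent to $(2\rho,\omega)=\dim X$ modulo $2$. Hence twisting by $\cO(\pm h)$ multiplies Euler characteristics at $\zeta$ by $(-1)^{\dim X}$. By Serre duality, $\chi$ is Hermitian. The Gram matrix is also unitriangular, so it is the identity. The last claim follows because $\chi$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
If totally nonnegative algebraic integers add up to $1$, then all but one vanish, as one sees by taking norms. Therefore, in any orthogonal decomposition of $\mathsf K$, a vector $e$ with $\chi(e,e)=1$ lies in one summand. This has two consequences. Every orthogonal summand of $\mathsf K$ is spanned by basis vectors. And the isometry $-\otimes\cO(1)$ induces a permutation $\theta$ of the coordinate lines, with $\theta^h=\mathrm{id}$.

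If $|o|<h$, then by Proposition \ref{criterion} we may replace $E_o$ by $E_o(|o|)$ in our collection. So these two objects span the same line. The cycles of $\theta$ thus have lengths $|o|$.

Now take a Lefschetz decomposition with blocks $\cB_i$. It gives a direct sum decomposition of $K_0^{\mathbb G_m}(X)$, and hence an orthogonal decomposition of $\mathsf K$. Let $S_i$ be the set of coordinate lines spanning the summand defined by $\cB_i$. Comparing the specialisations at $\zeta$ and at $1$ gives $|S_i|=\rk K_0(\cB_i)$. We have $S_0\supset S_1\supset\cdots$, and the sets $\theta^iS_i$ partition the set of lines. So the strings $\{\theta^ix:x\in S_i\}_{i\ge0}$, one for each $x\in S_0$, partition the cycles of $\theta$. Their lengths form the shape of the decomposition.
\end{proof}

\section{A strong collection on spinor varieties}\label{s:spinor}

Let $X=OG_+(n,2n)$ over $\bC$, with $N=n-1\ge2$. We construct a second cyclic family, this time made of explicit vector bundles. Recall that $\det\cU=\cO(-2)$ and $\omega_X=\cO(-2N)$.

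\subsection{Clifford relations}
We identify the two components of $OG(n,2n)$ by a reflection. A \emph{chain} is a sequence $(U_0,\dots,U_r)$ of maximal isotropic subspaces in which consecutive terms meet in a hyperplane. On varieties of chains, $\cO(a_0,\dots,a_r)$ denotes the product of the pullbacks of the $\cO(a_i)$.

The variety of chains $(U_0,U_1)$ has two projections $p,q$ to $X$, both $\bP^N$-bundles. Put $H=U_0\cap U_1$ and $\ell=U_0/H$. Then $U_1/H=\ell^{-1}$, $\ell=\cO(-1,1)$ and $\omega_p=\cO(N-1,-N-1)$. For $k\in\bZ$ define
\[
\psi_k(F)=p_*\big(q^*F\otimes\cO(k,-k-1)\big).
\]

\begin{lemma}\label{clifford}\leavevmode
\begin{enumerate}
\item The left adjoint of $\psi_k$ is $\psi_{k+N}[N]$.
\item $\psi_k\cO(t)=S^{t-k-1}\cU(t-1)$ for $k<t$, and $\psi_k\cO(t)=0$ for $t\le k<t+N$.
\item $\psi_k\psi_k=0$, and $\psi_k\psi_l\simeq\psi_l\psi_k[1]$ for $0<l-k<N$.
\item If $\psi_{k+N}F=0$, then $\psi_{k+N}\psi_kF\simeq F[-N]$.
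\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is relative duality, and (2) is the cohomology of $\bP^N$.

Let $M$ parametrise triples $(K,U_0,U_2)$, where $U_0,U_2$ lie in the same component and contain the $(n-2)$-dimensional subspace $K$. The maximal isotropic subspaces containing $K$ form two projective lines. On each of them, the sections of $\cO(1)$ form a rank two bundle with determinant $\det K^\vee$. Let $\cS$ be this bundle for the other component. The $\bP^1$-bundle over $M$ given by the choice of $U_1\supset K$ is the blow-up of the variety of chains $(U_0,U_1,U_2)$ along $U_0=U_2$. So we can compute compositions on it. The divisor $E=\{U_0=U_2\}\subset M$ has class $\cO(1,0,1)\otimes\det\cS^{-1}$.

The kernel of $\psi_k\psi_k$ has degree $-1$ on the fibres $\bP^1$, so this functor vanishes. For $b=l-k-1\ge0$, the functors $\psi_k\psi_l$ and $\psi_l\psi_k[1]$ are given by the kernels
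\[
\mathcal K=S^b\cS\otimes\cO(k,0,-l-1)\qquad\text{and}\qquad\mathcal K\big((b+1)E\big)
\]
on $M$. On $E=\mathrm{Gr}(n-2,\cU)$ put $Q=\cU/K$. Then $\cS|_E=Q(1)$ and $\cO(E)|_E=\det Q^{-1}$. So the quotient of the two kernels has factors $S^bQ\otimes(\det Q)^{-j}\otimes\cO(-2)$, for $1\le j\le b+1$. By Bott's theorem their direct images on $X$ vanish for $j<N$. For $j=b+1=N$ the direct image is $\det\cU^{-1}(-2)[1-N]=\cO[1-N]$. This proves (3) and (4).
\end{proof}

\subsection{The bundles}
Let $\Sigma$ be the set of functions $\sigma\colon\bZ\to\{0,1\}$ with $\sigma(i+N)=1-\sigma(i)$, and let $(c\sigma)(i)=\sigma(i-1)$. Write $\sigma_u$ for the word $\sigma(u)\dots\sigma(u+N-1)$, and $r_u(\sigma)$ for its number of $1$'s. If these $1$'s are at $a_1<\dots<a_r$, put
\[
F(\sigma,u)=\psi_{a_1}\cdots\psi_{a_r}\cO(u+N).
\]
Let $\lambda_i$ be the number of $0$'s of $\sigma_u$ to the right of $a_i$. Unwinding the definition gives $F(\sigma,u)=F^\lambda(u+N-r)$, where
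\[
F^\emptyset=\cO,\qquad F^{(\lambda_1,\lambda_2,\dots)}=p_*\big(\ell^{\lambda_1}\otimes q^*F^{(\lambda_2,\dots)}\big).
\]
Equivalently, $F^\lambda$ is the direct image, under $(U_0,\dots,U_r)\mapsto U_0$, of
\begin{equation}\label{chain}
\cO(-\lambda_1,\lambda_1-\lambda_2,\dots,\lambda_{r-1}-\lambda_r,\lambda_r).
\end{equation}

\begin{lemma}\label{bundles}
$F^\lambda$ is a homogeneous vector bundle. Its factors are $\Sigma^\lambda\cU$, once, and some $\Sigma^\kappa\cU$ with $\kappa\subsetneq\lambda$.
\end{lemma}

\begin{proof}
On the fibre over $U_0$, the bundle \eqref{chain} is nef and the anticanonical bundle $\cO(0,2,\dots,2,N+1)$ is ample. By Kodaira vanishing, $F^\lambda$ is a vector bundle.

By induction and the branching rule, $\ell^{\lambda_1}\otimes q^*F^{(\lambda_2,\dots)}$ has factors $\ell^a\otimes\Sigma^\nu H$ with $0\le a\le\lambda_1$ and $\nu\subset(\lambda_2,\dots)$. The case $(a,\nu)=\lambda$ occurs once. By Bott's theorem, each factor contributes either zero or a shift of $\Sigma^\kappa\cU$, for a partition $\kappa=(\nu_1-1,\dots,\nu_j-1,a+j,\nu_{j+1},\dots)$. Such a partition is contained in $\lambda$ and has size $a+|\nu|$.
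\end{proof}

For example, $F^{(1,1)}$ is an extension of $\cO$ by $\wedge^2\cU$, and $F^{(2,1)}$ is an extension of $\cU$ by $\Sigma^{2,1}\cU$. They do not split, by the next lemma. For $n=6$ they are therefore dual to the bundles $P$ and $Q$ of \cite{BFS}.

\begin{lemma}\label{lex}
For fixed $u$, the $F(\sigma,u)$ form a full exceptional collection. We have $\Ext^\bullet(F(\sigma,u),F(\tau,u))=0$ whenever $\sigma_u<\tau_u$ lexicographically.
\end{lemma}

\begin{proof}
Take $u=0$, and write $F_A$ for the bundle given by $A=\{a_1,\dots,a_r\}$. If $0\le b<N$ is smaller than all elements of $A$, Lemma \ref{clifford} gives
\begin{equation}\label{peel}
\psi_{b+N}F_A=0,\qquad\psi_{b+N}F_{\{b\}\cup A}=F_A[-N].
\end{equation}
Let $b=\min(A\cup B)$. By adjunction, $\Ext^\bullet(F_A,F_B)$ vanishes if $b\notin A$, and equals $\Ext^\bullet(F_{A\setminus b},F_{B\setminus b})$ if $b\in A\cap B$. Exceptionality and semiorthogonality follow by induction.

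Let $\cD$ be generated by the $F_A$. It is stable under $\psi_0,\dots,\psi_{N-1}$ by Lemma \ref{clifford}(3), and under $\psi_N$ by \eqref{peel}. It contains $\cO(N)$, as well as $S^j\cU(N-1)$ for $j\le n-2$. By the Koszul complexes of the tautological sequence, it contains $\wedge^j\cU^\vee(N-1)$ for $j\le n-2$. A half-spin representation tensored with $\cO(N)$ has a filtration with factors $\wedge^{n-2i}\cU^\vee(N-1)$, $i\ge0$. So $\cD$ contains the factor with $i=0$, which is $\cO(N+1)$. Applying $\psi_1,\dots,\psi_N$ to it, we get $\cD(1)\subset\cD$. Thus $\cD$ contains $\cO(t)$ for all $t\ge N$, and $\cD=\Db(X)$.
\end{proof}

\subsection{Semiorthogonality}

\begin{lemma}\label{monge}
Let $\sigma\ne\tau$ and $0<u-v\le N$, and suppose $\Ext^\bullet(F(\sigma,u),F(\tau,v))\ne0$. Then $r_j(\tau)\le r_j(\sigma)$ for all $j\in[v,u]$. If equality holds for all these $j$, then $\sigma=\tau$ on $[v,u-1]$ and $\tau_u<\sigma_u$.
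\end{lemma}

\begin{proof}
Let $\cQ_m$ be generated by the tensor products of $m$ bundles of the form $\wedge^i\cU(1)$. It is closed under duality, and the weights of its generators lie in $[-m/2,m/2]^n$. For $m<N$, the category $\cQ_m(-N)$ has no cohomology. Indeed, adding $\rho-N\omega=(N/2,N/2-1,\dots,-N/2)$ to such a weight gives $N+1$ numbers of absolute value less than $N$, all in $\bZ$ or all in $\frac12+\bZ$. Two of them have the same absolute value, so Bott's theorem applies.

We have $\wedge^i\cU\in\cQ_1(-1)$, and $S^i\cU\in\cQ_1(1)$ by the Koszul complexes. If $\kappa_{a+1}\le m$, then $\Sigma^\kappa\cU$ is a summand of a product of $a$ symmetric and $m$ exterior powers. So it lies in $\cQ_{a+m}(a-m)$. Apply this to the factors of $F(\tau,v)$, with $a$ the number of $1$'s of $\tau$ in $[v,j-1]$ and $m$ the number of $0$'s in $[j,v+N-1]$. We obtain
\[
F(\tau,v)\in\cQ_{N-r_j(\tau)}(j)\qquad\text{for } v\le j\le v+N .
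\]
For $j\in[v,u]$, the same statement for $\sigma$ at $j+N$ reads $F(\sigma,u)\in\cQ_{r_j(\sigma)}(j+N)$. Hence $F(\sigma,u)^\vee\otimes F(\tau,v)\in\cQ_{N+r_j(\sigma)-r_j(\tau)}(-N)$, and the first claim follows.

Suppose equality holds throughout. Since $r_{j+1}(\sigma)-r_j(\sigma)=1-2\sigma(j)$, the functions $\sigma$ and $\tau$ agree on $[v,u-1]$, and hence on $T=[v+N,u+N-1]$. In $F(\tau,v)$, write $\cO(v+N)=\psi_{v+N}\cdots\psi_{u+N-1}\cO(u+N)$, and move the functors $\psi_b$ with $b<u$ to the other side by adjunction. They become the functors $\psi_{b+N}$, which are indexed exactly by the zeros of $\sigma$ in $T$. By Lemma \ref{clifford}(3), our $\Ext^\bullet$ is therefore a shift of $\Ext^\bullet(F(\sigma',u),F(\tau',u))$, where $\sigma'_u,\tau'_u$ arise from $\sigma_u,\tau_u$ by replacing the common last $u-v$ letters by $1$'s. Lemma \ref{lex} gives $\tau_u<\sigma_u$.
\end{proof}

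Put
\[
f(\sigma,u)=\sum_{u\le i<j<u+N}(\sigma(j)-\sigma(i)),\qquad e(\sigma,u)=\sum_{i\ge0}2^{-i-1}\sigma(u+i),\qquad s=f-\tfrac12e .
\]
Then $e$ takes values in $(0,1)$ and increases with the lexicographic order of $\sigma_u$. A direct computation gives
\begin{equation}\label{step}
f(\sigma,u+1)-f(\sigma,u)=N-r_u(\sigma)-r_{u+1}(\sigma).
\end{equation}

Let us check (C3). If one of the inequalities of Lemma \ref{monge} is strict, then by \eqref{step} the inequality (C3) holds for $f$ with a margin of at least $1$, hence it holds for $s$. Otherwise the increments of $f$ agree. In that case $e(\sigma,v)-e(\tau,v)=2^{v-u}(e(\sigma,u)-e(\tau,u))$ and $e(\sigma,u)>e(\tau,u)$, so (C3) holds again.

Thus $(F,s)$ is a cyclic family, and the maximisers of $s(-,0)$ are the words selected in the introduction. Such a word starts with $0$ and has $r=\lfloor N/2\rfloor$ letters $1$. Indeed, \eqref{step} gives $r_{-1}+r_0\le N\le r_0+r_1$, so $|N-2r_0|\le1$. If $N=2r_0-1$, then $\sigma(-1)=0$ and $f(\sigma,-1)=f(\sigma,0)$, while $e(\sigma,-1)<e(\sigma,0)$. This contradicts maximality. So $N\ge2r_0$, which forces $r_1=r_0+1$, that is, $\sigma(0)=0$.

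Consequently, every $\lambda(o)$ has at most $r$ rows and at most $N-r-1$ columns, and the selected bundles are $F^{\lambda(o)}(N-r)$. We set
\[
E_o=(F^{\lambda(o)})^\vee .
\]
Dualising and twisting the second decomposition in \eqref{two} shows that these bundles satisfy the conclusions of Theorem \ref{A}.

\subsection{End of the proof of Theorem \ref{C}}
By Lemma \ref{bundles}, the vanishing of higher Ext groups reduces to the following statement.

\begin{lemma}
Let $r=\lfloor N/2\rfloor$, and let $\lambda,\nu$ have at most $r$ rows, with $\lambda_1<N-r$. Then $H^{>0}(X,\Sigma^\nu\cU^\vee\otimes F^\lambda(t))=0$ for $t\ge0$.
\end{lemma}

\begin{proof}
Let $Z$ parametrise a chain $(U_0,\dots,U_r)$ together with two complete flags
\[
J_1\subset\dots\subset J_r=K_0\supset K_1\supset\dots\supset K_r=0
\]
in an $r$-dimensional subspace of $U_0$, subject to $K_i\subset U_i$ for all $i$. It is a smooth tower over $X$: choose $K_0$, then the two flags, and then successively a hyperplane of $U_{i-1}/K_i$, which determines $U_i$. Forgetting $K_1,\dots,K_{r-1}$ is a birational morphism onto a smooth variety, since generically $K_i=K_{i-1}\cap U_i$.

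Let $h_i$ be the class of $\cO(1)$ pulled back by $U_i$, and put $d_i=c_1(K_i^\vee)$ and $e_i=c_1(J_i^\vee)$. By Borel--Weil and \eqref{chain}, we must compute the cohomology on $Z$ of the divisor
\[
D=(t-\lambda_1)h_0+\sum_{i=1}^r(\lambda_i-\lambda_{i+1})h_i+\sum_{i=1}^r(\nu_i-\nu_{i+1})e_i .
\]
The contributions to the anticanonical class of $Z$ are the following:
\begin{itemize}
\item $(2N-2r)h_0+nd_0$, from the pair $K_0\subset U_0$;
\item $2\sum_{0<i<r}(e_i+d_i)-2(r-1)d_0$, from the two flags;
\item $(n-r+i)(h_i-h_{i-1})+2h_{i-1}-d_i$, from the choice of $U_i$, for $1\le i\le r$.
\end{itemize}
Their sum is
\[
-K_Z=(N-r)h_0+nh_r+(n-2r+2)d_0+\sum_{0<i<r}(h_i+d_i+2e_i).
\]
All coefficients of $D-K_Z$ are positive. Since $Z$ embeds in the product of the corresponding Grassmannians, $D-K_Z$ is ample, and Kodaira vanishing applies.
\end{proof}

Finally, let $N$ be a power of $2$. The length of an orbit divides $2N$ but not $N$, so it equals $h=2N$, and the collection is rectangular. Put $T=\bigoplus_oE_o$ and $R=\bigoplus_tH^0(\cO(t))$. The $R$-module $M=\bigoplus_tH^0(T(t))$ is reflexive, and
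\[
A=\End_R(M)=\bigoplus_{t\in\bZ}\Hom(T,T(t)).
\]
For $0<i<\dim X$, the group $\Ext^i(T,T(t))$ vanishes for all $t$. For $t\ge0$ we have just proved it, for $-h<t<0$ it is semiorthogonality, and for $t\le-h$ it follows by Serre duality. So $A$ is a maximal Cohen--Macaulay $R$-module.

The pullback of $\bigoplus_{0\le i<h}T(i)$ to the total space of $\omega_X$ is a tilting bundle. That space is smooth and projective over an affine variety, so the endomorphism algebra has finite global dimension \cite[Theorem 7.6]{HV}. This algebra is the $h$-th quasi-Veronese algebra of $A$, which has the same category of graded modules as $A$. Hence $A$ has finite global dimension, and it is a noncommutative crepant resolution of $R$ in the sense of \cite{VdB}.\qed

\end{document}
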